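\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\heis}{\mathbb{H}}
\newcommand{\hor}{\nabla_{H}}
\newcommand{\hess}{\nabla^2_{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[The normalized $p$-Laplace flow in the Heisenberg group]
{On the $C^{1,\alpha}$ regularity and uniqueness of solutions to the normalized parabolic $p$-Laplace equation in the Heisenberg Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that viscosity solutions of the normalized parabolic $p$-Laplace equation in $\heis^n$ have locally bounded vertical derivative and H\"older continuous horizontal gradient, for all $n\geq1$ and $1<p<\infty$. We also prove the comparison principle for $1\leq p<\infty$ in every Carnot group of step two. For $p=1$ this gives the uniqueness of the level set flow by horizontal mean curvature, with no restriction on characteristic points.
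\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We establish gradient regularity and uniqueness for the normalized parabolic $p$-Laplace equation in the Heisenberg groups. The uniqueness part holds in any Carnot group of step two. We write such a group as $G=\R^m\times\R^{m'}$, with points $P=(x,z)$ and product
\[
(x,z)*(x',z')=\Big(x+x',\,z+z'+\frac12[x,x']\Big),
\]
where $[\cdot,\cdot]:\R^m\times\R^m\to\R^{m'}$ is bilinear and skew-symmetric. Let $X_1,\dots,X_m$ be the left-invariant fields that agree with $\partial_{x_1},\dots,\partial_{x_m}$ at the origin. We set $\hor u=(X_iu)_i$ and $\hess u=\frac12(X_iX_ju+X_jX_iu)_{i,j}$.

The Heisenberg group $\heis^n$ is the case $m=2n$, $m'=1$, $[x,x']=\sum\sigma_{ij}x_ix_j'$, where $\sigma_{i,n+i}=-\sigma_{n+i,i}=1$ and the other entries vanish. There $X_iX_j-X_jX_i=\sigma_{ij}T$, with $T=\partial_z$. On $\heis^n\times\R$ we use the distance
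\[
d\big((P,t),(P',t')\big)=\max\{|\xi|,|\zeta|^{1/2},|t-t'|^{1/2}\},\qquad (\xi,\zeta)=P'^{-1}*P.
\]
Its open balls are denoted by $Q_r(Z)$, or by $Q_r$ if the center is understood.

The equation we consider is
\begin{equation}\label{eq}
u_t=\tr\hess u+(p-2)\frac{\langle\hess u\,\hor u,\hor u\rangle}{|\hor u|^2}.
\end{equation}
Its right-hand side equals $|\hor u|^{2-p}\sum_iX_i(|\hor u|^{p-2}X_iu)$. Solutions are meant in the viscosity sense of Definition \ref{def}. Let $\alpha_*=\alpha_*(n,p)\in(0,1]$ be the critical H\"older exponent for the same equation in the Euclidean space $\R^{2n}$; see Section \ref{previous}. Our results are the following.

\begin{theorem}\label{main}
Let $1<p<\infty$, let $u$ be a solution of \eqref{eq} in an open set $\mathcal U\subset\heis^n\times\R$, and let $Q_R\subset\subset\mathcal U$. Then
\begin{equation}\label{lip}
R\,\|\hor u\|_{L^\infty(Q_{R/2})}+R^2\,\|Tu\|_{L^\infty(Q_{R/2})}\leq C(n,p)\osc_{Q_R}u .
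\end{equation}
Moreover $\hor u$ exists at every point, and for $0<\alpha<\alpha_*$ and $Z=(x,z,t)$, $Z_0=(x_0,z_0,t_0)$ in $Q_{R/2}$ we have
\begin{align}
|u(Z)-u(Z_0)-\langle\hor u(Z_0),x-x_0\rangle|&\leq C\Big(\frac{d(Z,Z_0)}R\Big)^{1+\alpha}\osc_{Q_R}u,\label{taylor}\\
R\,|\hor u(Z)-\hor u(Z_0)|&\leq C\Big(\frac{d(Z,Z_0)}R\Big)^{\alpha}\osc_{Q_R}u,\label{holder}
\end{align}
where $C=C(n,p,\alpha)$.
\end{theorem}

Euclidean solutions are solutions of \eqref{eq} that do not depend on $z$. Hence \eqref{taylor} fails for $\alpha_*<\alpha<1$.

\begin{theorem}\label{comparison}
Let $G$ have step two, let $1\leq p<\infty$ and let $\Omega\subset G$ be bounded and open. Let $u$ and $-v$ be upper semicontinuous on $\overline\Omega\times[0,t_1)$. Suppose that $u$ is a subsolution and $v$ a supersolution of \eqref{eq} in $\Omega\times(0,t_1)$. If $u\leq v$ on $(\overline\Omega\times\{0\})\cup(\partial\Omega\times[0,t_1))$, then $u\leq v$ in $\Omega\times(0,t_1)$.
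\end{theorem}

For $p=1$, \eqref{eq} is the level set equation of the horizontal mean curvature flow. The next statement shows that this flow is well defined on compact sets.

\begin{Cor}\label{flow}
Let $G$ have step two and $1\leq p<\infty$. Let $u,v\in C(G\times[0,t_1))$ be bounded solutions of \eqref{eq} whose initial values $u_0,v_0$ have limits at infinity.
\begin{enumerate}
\item If $u_0\leq v_0$, then $u\leq v$. In particular $u$ is determined by $u_0$.
\item If $p=1$, both limits are negative and $\{u_0\geq0\}\subset\{v_0\geq0\}$, then $\{u(\cdot,t)\geq0\}\subset\{v(\cdot,t)\geq0\}$ for all $t$.
\end{enumerate}
\end{Cor}

In Euclidean space, \eqref{eq} is the continuum limit of time-dependent tug-of-war games with noise \cite{MPR}. The H\"older continuity of the gradient is due to Jin and Silvestre \cite{JS}.

In the Heisenberg group, gradient regularity has been studied for equations in divergence form. For $p$-harmonic functions it was obtained by Zhong \cite{Z} when $p\geq2$ and by Mukherjee and Zhong \cite{MZ} when $1<p<2$. Ricciotti \cite{R} gave a different proof in $\heis^1$ for $p>4$. Parabolic equations in divergence form are treated in \cite{CCG,CCZ1}. All these proofs rely on energy estimates, which are not available for \eqref{eq}. The study of \eqref{eq} is Problem (v) in the survey of Capogna, Citti and Zhong \cite{CCZ2}, where it is described as completely open in the sub-Riemannian setting. Theorem \ref{main} settles the interior gradient regularity in $\heis^n$.

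For $p=1$ the Euclidean comparison principle goes back to Evans and Spruck \cite{ES} and to Chen, Giga and Goto \cite{CGG}. In a Carnot group $\hor u$ can vanish where the full gradient does not, and their argument breaks down at these characteristic points. Capogna and Citti \cite{CC} proved existence, and comparison under a stronger ordering of the initial data; see also \cite{DDR} for existence. Ferrari, Liu and Manfredi \cite{FLM} proved uniqueness for axisymmetric data in $\heis^1$. Baspinar and Citti \cite{BC} obtained uniqueness in step two for a different notion of solution, modeled on the Riemannian approximation. To our knowledge, the comparison principle for arbitrary viscosity solutions was open even in $\heis^1$. For $p>1$, uniqueness for parabolic equations of $p$-Laplace type in Carnot groups was studied in \cite{BM}; we do not use those results.

The proof of Theorem \ref{main} has a point in common with \cite{R}. Differentiating the equation horizontally produces the term $\hor Tu$. In \cite{R} two integrations by parts exchange it for second horizontal derivatives, which can be absorbed thanks to the form of the equation. After that, $Tu$ is only a lower order term in a Euclidean iteration. Here we have no energy, and we remove $\hor Tu$ pointwise. Given a cut-off function $\chi$, we replace $\chi Tu$ by
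\[
w=\chi\,Tu+\sum_{k,l}\sigma_{kl}\,X_l\chi\,X_ku .
\]
In the linearized equation for $w$, the terms containing $\hor Tu$ cancel, and so do those that are singular at $\hor u=0$. What remains is controlled by first and second horizontal derivatives. The function $w$ is the derivative of $u$ along a contact vector field \cite{KR}. We use it in a Bernstein argument that combines horizontal and vertical derivatives, as is done in \cite{BG} for linear equations.

This gives an a priori estimate, and Theorem \ref{comparison} is needed to transfer it to all viscosity solutions. We prove that theorem by doubling the variables and identifying the two horizontal spaces by a rotation. The rotation plays the role of parallel transport in the Riemannian theory \cite{AJM}. The contact field restricts Theorem \ref{main} to $\heis^n$, and the rotation restricts Theorem \ref{comparison} to step two. We make no claim for other groups.

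\section{Preliminaries}

\subsection{The Normalized $p$-Laplace Equation}
The letter $D$ denotes Euclidean derivatives in space. For $a\in\R^m$ the curve $s\mapsto P*(sa,0)$ is a straight line with velocity $E_Pa=(a,\frac12[x,a])$. Therefore
\begin{equation}\label{jets}
\hor\phi=E_P^{\top}D\phi,\qquad \hess\phi=E_P^{\top}D^2\phi\,E_P .
\end{equation}
Put $A(\nu)=I+(p-2)\nu\otimes\nu$. For $|\nu|\leq1$,
\begin{equation}\label{ell}
\lambda I\leq A(\nu)\leq\Lambda I,\qquad\lambda=\min\{1,p-1\},\quad\Lambda=\max\{1,p-1\}.
\end{equation}
We call $\nu$ \emph{admissible for} $N\in\R^m$ if either $N\neq0$ and $\nu=N/|N|$, or $N=0$ and $|\nu|\leq1$. This relation is closed under limits.

\begin{Def}\label{def}
An upper semicontinuous function $u$ is a subsolution of \eqref{eq} if the following holds for every $\phi$ of class $C^2$ in space and $C^1$ in time. At each local maximum of $u-\phi$ there is a vector $\nu$, admissible for $\hor\phi$, such that
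\[
\phi_t\leq\tr\big(A(\nu)\hess\phi\big).
\]
A function $v$ is a supersolution if $-v$ is a subsolution. A solution is a continuous function that is both.
\end{Def}

This is the convention of \cite{ES,CC}. The definition by semicontinuous envelopes requires $|\nu|=1$, so our results cover it as well. The equation is invariant under left translations, under the dilations $(x,z,t)\mapsto(rx,r^2z,r^2t)$, and under $u\mapsto c_1u+c_2$.

In $\heis^n$, for $p>1$, we also use a non degenerate equation. Let $0<\eps\leq1$, $Y_0=\eps T$, $Y_i=X_i$ for $1\leq i\leq2n$, and $Y=(Y_0,\dots,Y_{2n})$. The equation is
\begin{equation}\label{reg}
u_t=\sum_{i,j=0}^{2n}a_{ij}(Yu)\,Y_iY_ju,\qquad a(g)=I+(p-2)\frac{g\otimes g}{\eps^2+|g|^2}.
\end{equation}
The matrix $a$ satisfies the bounds in \eqref{ell}.

\subsection{Previous Results}\label{previous}
We need four results from the Euclidean theory. The first is the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. Its boundedness hypothesis holds because of \eqref{ell}.

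\begin{Lemma}\label{sums}
Let $u$ be a subsolution and $v$ a supersolution of \eqref{eq}. Suppose that $u(P,t)-v(P',t)-\varphi(P,P',t)$ has an interior local maximum, with $\varphi\in C^2$. Then for every $\mu>0$ there are $(\tau,D_P\varphi,\mathcal X)$ in the closed parabolic superjet of $u$ and $(\tau',-D_{P'}\varphi,\mathcal X')$ in the closed parabolic subjet of $v$, at the corresponding points, such that
\[
\tau-\tau'=\varphi_t,\qquad\begin{pmatrix}\mathcal X&0\\0&-\mathcal X'\end{pmatrix}\leq D^2\varphi+\mu I .
\]
\end{Lemma}

The second is classical solvability; see \cite[Chapter VI]{LSU} and \cite[Chapter XII]{L}.

\begin{Lemma}\label{solv}
Let $\mathcal B$ be a Euclidean ball. Let $\mathcal A(P,q)$ be a smooth symmetric matrix for $P\in\overline{\mathcal B}$, with eigenvalues bounded above and away from zero, and with $|D_P\mathcal A|+(1+|q|)|D_q\mathcal A|$ bounded. Then the equation $u_t=\tr(\mathcal A(P,Du)D^2u)$ in $\mathcal B\times(-1,1)$, with continuous data on the parabolic boundary, has a solution that is smooth inside and continuous on the closure.
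\end{Lemma}

For fixed $\eps$, equation \eqref{reg} is of this type. Indeed $\mathcal A(P,q)=E\,a(E^\top q)E^\top$, where $E$ is the invertible matrix whose columns are the fields $Y_i$.

The third is the Krylov--Safonov growth lemma for viscosity supersolutions \cite{W,IS2}. Let $\mathcal M^\pm$ be the Pucci operators in $\R^{2n}$ with constants $0<\lambda\leq\Lambda$, and let $K_r=\{|x-x_0|<r\}\times(t_0-r^2,t_0]$.

\begin{Lemma}\label{growth}
There are $c\in(0,1)$ and $C$, depending only on $n,\lambda,\Lambda$, with the following property. Let $r\leq1$, $\delta\geq0$, and let $U\geq0$ be continuous with $U_t\geq\mathcal M^-(D^2U)-\delta$ in $K_r$ in the viscosity sense. Suppose that $U\geq h$ on at least half, in measure, of the set $\{|x-x_0|<r/2\}\times(t_0-\frac34r^2,t_0-\frac12r^2)$. Then $U\geq ch-C\delta$ in $K_{r/2}$.
\end{Lemma}

Finally, consider \eqref{eq} in $\R^{2n}$, with $D$ and $D^2$ in place of $\hor$ and $\hess$. There the usual variants of Definition \ref{def} are equivalent. We define $\alpha_*$ as the supremum of the $\beta\in(0,1)$ with the following property: for every solution $h$ defined near the origin there is an affine function $\ell(x)$ with
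\begin{equation}\label{euclid}
h(x,t)-\ell(x)=O\big((|x|+|t|^{1/2})^{1+\beta}\big)\quad\text{as }(x,t)\to0 .
\end{equation}
The main theorem of \cite{JS} gives $\alpha_*>0$ for $1<p<\infty$.

\section{Comparison Principle in Groups of Step Two}
For $P,P'\in G$ write $(\xi,\zeta)=P'^{-1}*P$. Given $\eps>0$ and $0<\gamma\leq1$, consider the $C^2$ function
\[
\omega(P,P')=\frac1\eps\Big(\frac{|\xi|^{2+\gamma}}{2+\gamma}+\frac{|\zeta|^2}2\Big).
\]
Define vectors $N,N'\in\R^m$ and a quadratic form $\mathcal Q$ on $\R^m\times\R^m$ by
\[
\omega\big(P*(sa,0),P'*(sb,0)\big)=\omega(P,P')+s\big(\langle N,a\rangle-\langle N',b\rangle\big)+\frac{s^2}2\mathcal Q(a,b)+o(s^2).
\]

\begin{Lemma}\label{coupling}
If $\xi=0$, then $\mathcal Q(a,0)=\mathcal Q(0,b)=0$ for all $a,b$. If $\xi\neq0$, then $N'\neq0$ and there is an orthogonal matrix $O$ such that
\begin{equation}\label{rot}
N=ON',\qquad\mathcal Q(Ob,b)\leq C\,\frac{\gamma|\zeta|+|\xi|^2}{\eps}\,|b|^2\quad\text{for all }b\in\R^m,
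\end{equation}
where $C$ depends only on $G$.
\end{Lemma}

\begin{proof}
The group law gives
\[
(-sb,0)*(\xi,\zeta)*(sa,0)=\Big(\xi+s(a-b),\ \zeta+\frac s2[\xi,a+b]+\frac{s^2}2[a,b]\Big).
\]
Let $k=|\xi|^\gamma/\eps$, and define the skew-symmetric matrix $J$ by $\langle Ja,b\rangle=\langle\zeta,[a,b]\rangle/\eps$. Then $\|J\|\leq C|\zeta|/\eps$. If $\xi=0$ we find $\mathcal Q(a,b)=\langle Ja,b\rangle$, which proves the first claim.

If $\xi\neq0$, put $e=\xi/|\xi|$. Differentiating we obtain
\[
N=\big(kI+\tfrac12J\big)\xi,\qquad N'=\big(kI-\tfrac12J\big)\xi,
\]
\[
\mathcal Q(a,b)=k|a-b|^2+\langle Ja,b\rangle+\gamma k\langle a-b,e\rangle^2+\frac{|[\xi,a+b]|^2}{4\eps}.
\]
Since $k>0$ and
\begin{equation}\label{cayley}
\big|(kI\pm\tfrac12J)y\big|^2=k^2|y|^2+\tfrac14|Jy|^2\qquad\text{for all }y\in\R^m,
\end{equation}
the matrix $O=(kI+\frac12J)(kI-\frac12J)^{-1}$ is well defined and orthogonal. Also $N'\neq0$ and $N=ON'$.

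Write $b=ky-\frac12Jy$, so that $a=Ob=ky+\frac12Jy$. Then $a-b=Jy$ and
\[
\langle Ja,b\rangle=\big\langle kJy+\tfrac12J^2y,\ ky-\tfrac12Jy\big\rangle=-k|Jy|^2 .
\]
Thus the first two terms of $\mathcal Q(a,b)$ cancel. By \eqref{cayley} we have $k|y||Jy|\leq|b|^2$, so the third term is at most $\gamma k|Jy|^2\leq\gamma\|J\||b|^2$. The fourth is at most $C|\xi|^2|b|^2/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
Suppose the conclusion fails. After decreasing $t_1$ slightly, we may assume that $u$ and $-v$ are upper semicontinuous on $\overline\Omega\times[0,t_1]$, hence bounded above. For some $\kappa>0$ we have
\[
M:=\max_{\overline\Omega\times[0,t_1)}\Big(u-v-\frac\kappa{t_1-t}\Big)>0 .
\]
Choose $\gamma=\eps^2$. Let $(P,P',t)$, which depends on $\eps$, be a maximum point over $\overline\Omega\times\overline\Omega\times[0,t_1)$ of
\[
u(P,t)-v(P',t)-\omega(P,P')-\frac\kappa{t_1-t}.
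\]
Put $\Psi=\frac12(|\xi|^2+|\zeta|^2)$, which vanishes exactly when $P=P'$. On $\overline\Omega\times\overline\Omega$ we have $|\omega-\Psi/\eps|\leq C\gamma/\eps=C\eps$. Let $M_\eps$ be the maximum of the function above with $\Psi/\eps$ in place of $\omega$. By compactness and semicontinuity, $M_\eps\to M$ as $\eps\to0$. Evaluating at our maximum point gives $M_{2\eps}\geq M_\eps-C\eps+\Psi/(2\eps)$. Therefore
\begin{equation}\label{small}
|\xi|^2/\eps\leq2\Psi/\eps\longrightarrow0 .
\end{equation}
Every cluster point of $(P,P',t)$ has the form $(P_0,P_0,t_0)$, where $(P_0,t_0)$ realizes $M$. Since $M>0$, such a point lies in $\Omega\times(0,t_1)$. So the maximum is interior for small $\eps$.

Apply Lemma \ref{sums} with $\varphi=\omega+\kappa/(t_1-t)$, and set $H=E_P^\top\mathcal XE_P$ and $H'=E_{P'}^\top\mathcal X'E_{P'}$. Recall that $s\mapsto(P*(sa,0),P'*(sb,0))$ is a straight line. Hence, if $\mu$ is small enough,
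\begin{equation}\label{matrix}
\langle Ha,a\rangle-\langle H'b,b\rangle\leq\mathcal Q(a,b)+\eps(|a|^2+|b|^2)\quad\text{for all }a,b.
\end{equation}
By \eqref{jets} and Definition \ref{def}, there are $\nu$ admissible for $N$ and $\nu'$ admissible for $N'$ with
\begin{equation}\label{visc}
\frac\kappa{t_1^2}\leq\tau-\tau'\leq\tr\big(A(\nu)H\big)-\tr\big(A(\nu')H'\big).
\end{equation}

\noindent{\bf Case 1.} $\xi=0$. By Lemma \ref{coupling} and \eqref{matrix}, $H\leq\eps I$ and $H'\geq-\eps I$. Since $0\leq A\leq\Lambda I$, the right-hand side of \eqref{visc} is at most $2m\Lambda\eps$.

\noindent{\bf Case 2.} $\xi\neq0$. Then $\nu=O\nu'$, so $A(\nu)=OA(\nu')O^\top$. Taking $a=Ob$ in \eqref{matrix} and using \eqref{rot} with $\gamma=\eps^2$, we get
\[
O^\top HO-H'\leq C\big(\eps+|\xi|^2/\eps\big)I .
\]
The right-hand side of \eqref{visc} equals $\tr\big(A(\nu')(O^\top HO-H')\big)$. It is therefore at most $C(\eps+|\xi|^2/\eps)$.

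In both cases \eqref{small} contradicts \eqref{visc} when $\eps$ is small.
\end{proof}

\begin{rem}
With $\gamma=0$, Case 2 still works, but \eqref{matrix} no longer gives the signs of $H$ and $H'$ in Case 1, which is the case of characteristic points. Any $\gamma>0$ gives these signs, at the cost of the error $\gamma|\zeta|/\eps$ in Case 2. This is why $\gamma$ must tend to zero with $\eps$.
\end{rem}

\section{Main Estimate}
From now on $G=\heis^n$ and $1<p<\infty$. Let $\mathcal B$ be the Euclidean unit ball of $\R^{2n+1}$ and $\mathcal C=\mathcal B\times(-1,1)$. For cylinders centered at the origin we have $Q_{1/2}\subset\subset\mathcal C\subset Q_1$. In this section $C$ depends only on $n$ and $p$.

\begin{Prop}\label{fund}
Let $u\in C^\infty(\mathcal C)\cap C(\overline{\mathcal C})$ solve \eqref{reg}, with $|u|\leq1$. Then
\[
|\hor u|+|Tu|\leq C\quad\text{in }Q_{1/2}.
\]
\end{Prop}

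\begin{proof}
Repeated indices are summed from $0$ to $2n$. We set $\sigma_{0j}=\sigma_{j0}=0$, so that $Y_iY_j-Y_jY_i=\sigma_{ij}T$. Write
\[
g=Yu,\qquad S_{ij}=Y_ig_j,\qquad W=(\eps^2+|g|^2)^{1/2},\qquad\nu=g/W .
\]
Then $S_{ij}-S_{ji}=\sigma_{ij}Tu$, and in particular $|Tu|\leq2|S|$. The linearization of \eqref{reg} is $L=\partial_t-a_{ij}Y_iY_j-b_iY_i$, where
\[
b_l=\frac{\partial a_{ij}}{\partial g_l}S_{ij},\qquad\text{that is,}\qquad b=\frac{p-2}W\big(S\nu+S^\top\nu-2\langle S\nu,\nu\rangle\nu\big).
\]
The drift $b$ is not bounded uniformly in $\eps$, but
\begin{equation}\label{drift}
|b||g|\leq C|S|.
\end{equation}
We will use the rule $L(fh)=fLh+hLf-2a_{ij}Y_if\,Y_jh$.

\smallskip
\noindent{\bf Step 1. The derivatives.} The field $T$ commutes with every $Y_i$. Moreover
\[
Y_kY_iY_ju=Y_iY_jg_k+\sigma_{ki}Y_jTu+\sigma_{kj}Y_iTu,\qquad Y_kg_l=Y_lg_k+\sigma_{kl}Tu .
\]
Differentiating \eqref{reg} therefore gives
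\begin{equation}\label{der}
L(Tu)=0,\qquad Lg_k=\sigma_{ki}\Gamma_i,\qquad\text{where }\ \Gamma_i=2a_{ij}Y_jTu+b_i\,Tu .
\end{equation}
Now $g_k\sigma_{ki}Tu=W(S^\top\nu-S\nu)_i$, and this vector is orthogonal to $\nu$. Hence
\[
g_k\sigma_{ki}b_i\,Tu=(p-2)\big(|S^\top\nu|^2-|S\nu|^2\big).
\]
Also $a_{ij}S_{ik}S_{jk}=|S|^2+(p-2)|S^\top\nu|^2$ and $g_k\sigma_{ki}a_{ij}=g_k\sigma_{kj}$. The terms with $S^\top\nu$ cancel, and we obtain
\begin{equation}\label{bochner}
\tfrac12L|g|^2=-|S|^2-(p-2)|S\nu|^2+2g_k\sigma_{kj}Y_jTu\leq-\lambda|S|^2+2|g||YTu| .
\end{equation}

\smallskip
\noindent{\bf Step 2. Removing the derivatives of $Tu$.} Fix $\eta\in C_0^\infty(\mathcal C)$ with $0\leq\eta\leq1$ and $\eta=1$ on $Q_{1/2}$. Put
\[
\chi=\eta^2,\qquad c_k=\sigma_{kl}Y_l\chi,\qquad w=\chi\,Tu+c_kg_k .
\]
The matrix $(\sigma_{kl})_{k,l\geq1}$ is orthogonal. Thus $c_k\sigma_{ki}=Y_i\chi$ for $i\geq1$, while $c_k\sigma_{k0}=0$. By \eqref{der},
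\begin{align*}
L(\chi Tu)&=Tu\,(\chi_t-a_{ij}Y_iY_j\chi)-\Gamma_iY_i\chi,\\
L(c_kg_k)&=\Gamma_iY_i\chi-\Gamma_0Y_0\chi+g_kLc_k-2a_{ij}Y_ic_k\,S_{jk}.
\end{align*}
The sums $\Gamma_iY_i\chi$ cancel when we add these identities. The remaining term with $\Gamma$ carries a factor $\eps$, and since $\eps Tu=g_0$ it equals
\[
\Gamma_0Y_0\chi=(2a_{0j}S_{j0}+b_0g_0)\,T\chi .
\]
Using \eqref{drift} here and in $g_kLc_k$, we conclude that
\begin{equation}\label{Lw}
|Lw|\leq C(|S|+|g|).
\end{equation}

\smallskip
\noindent{\bf Step 3. The maximum principle.} Since $|Y\chi|+|c|\leq C\eta$, we have
\begin{equation}\label{wbounds}
|w|\leq C(\eta^2|S|+\eta|g|),\qquad|Yw-\eta^2YTu|\leq C(\eta|S|+|g|).
\end{equation}
From \eqref{Lw} and \eqref{wbounds},
\[
Lw^2\leq2|w||Lw|-2\lambda|Yw|^2\leq-\lambda\eta^4|YTu|^2+C\big(\eta^2|S|^2+|g|^2\big).
\]
From \eqref{bochner}, \eqref{drift} and Young's inequality,
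\begin{align*}
L(\eta^2|g|^2)&\leq-2\lambda\eta^2|S|^2+4\eta^2|g||YTu|+C\eta|g||S|+C|g|^2\\
&\leq-\lambda\eta^2|S|^2+4\eta^2|g||YTu|+C|g|^2 .
\end{align*}
Finally $Lu=-\langle b,g\rangle$ and $|u|\leq1$, so
\[
Lu^2\leq-2\lambda|g|^2+C|S| .
\]
Let $\Phi=w^2+M_1\eta^2|g|^2+M_2u^2$. Note that
\[
4M_1\eta^2|g||YTu|\leq\lambda\eta^4|YTu|^2+4M_1^2|g|^2/\lambda .
\]
Choosing first $M_1$ and then $M_2$ large, depending only on $n$ and $p$, we get
\[
L\Phi\leq-\eta^2|S|^2-|g|^2+C_1|S|,\qquad C_1=C_1(n,p).
\]
Consider a maximum point of $\Phi$ in $\overline{\mathcal C}$. If $\eta=0$ there, then $\Phi\leq M_2$. Otherwise the point is interior and $L\Phi\geq0$, so
\[
\eta^2|S|^2+|g|^2\leq C_1|S| .
\]
This implies $\eta^2|S|\leq C_1$, and then $\eta^2|g|^2\leq C_1\eta^2|S|\leq C_1^2$. By \eqref{wbounds}, $\Phi\leq C$ at this point, hence everywhere. In $Q_{1/2}$ we have $\eta=1$ and $w=Tu$, which finishes the proof.
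\end{proof}

We now pass to the limit.

\begin{proof}[Proof of \eqref{lip}]
By invariance we may assume that $Q_R=Q_1$ is centered at the origin and that $|u|\leq1$. Let $u^\eps$ be the solution of \eqref{reg} in $\mathcal C$ that agrees with $u$ on the parabolic boundary, given by Lemma \ref{solv}. The maximum principle gives $|u^\eps|\leq1$. By Proposition \ref{fund}, it suffices to show that $u^\eps\to u$ locally uniformly.

For a point $Z_0=(P_0,t_0)$ of the parabolic boundary define, with Euclidean products and norms,
\[
\psi=\begin{cases}1-\langle P,P_0\rangle-\frac14|x-x_0|^2+\frac\lambda4(t-t_0)^2&\text{if }|P_0|=1,\\[2pt]
|P-P_0|^2+C(t+1)&\text{if }|P_0|<1,\ t_0=-1.\end{cases}
\]
Then $\psi(Z_0)=0$ and $\psi>0$ elsewhere in $\overline{\mathcal C}$, because $1-\langle P,P_0\rangle\geq\frac12|P-P_0|^2$ in the first case. We claim that $\psi_t\geq a_{ij}Y_iY_j\psi$ for every symmetric $a$ with $\lambda I\leq a\leq\Lambda I$ and every $\eps$. In the second case this holds for $C$ large. In the first case $a_{ij}Y_iY_j$ annihilates affine functions, so $a_{ij}Y_iY_j\psi\leq-n\lambda\leq\psi_t$.

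By the linear maximum principle, for each $\delta>0$ there is $C_\delta$, independent of $\eps$, such that $|u^\eps-u(Z_0)|\leq\delta+C_\delta\psi$ in $\mathcal C$. Hence the upper and lower relaxed limits $\overline u$ and $\underline u$ of $u^\eps$ coincide with $u$ on the parabolic boundary.

Suppose that $\overline u-\phi$ has a strict local maximum at an interior point $Z$. Along a sequence $\eps\to0$, the function $u^\eps-\phi$ has local maxima at points tending to $Z$. At those points $\phi_t\leq a_{ij}(Y\phi)Y_iY_j\phi$. The terms with an index $0$ are $O(\eps)$. The horizontal part of $Y\phi/(\eps^2+|Y\phi|^2)^{1/2}$ converges, along a subsequence, to a vector admissible for $\hor\phi(Z)$. Thus $\overline u$ is a subsolution of \eqref{eq}, and likewise $\underline u$ is a supersolution.

Theorem \ref{comparison} gives $\overline u\leq u\leq\underline u$, which is the required convergence.
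\end{proof}

\section{Oscillation Estimate}
Under dilations, a bound on $Tu$ is of lower order than a $C^{1,\alpha}$ bound when $\alpha<1$. So at small scales $u$ is close to a Euclidean solution. We exploit this by an improvement of flatness, following the scheme of \cite{IS1,AP}. In this section, affine functions depend on $x$ only.

\begin{Prop}\label{flat}
Let $0<\alpha<\alpha_*$. There is $\delta=\delta(n,p,\alpha)\in(0,\frac12)$ with the following property. Let $u$ solve \eqref{eq} in the cylinder $Q_1$ centered at the origin. Suppose that $\|Tu\|_{L^\infty(Q_1)}\leq\delta$ and that $|u-\ell|\leq1$ in $Q_1$ for some affine $\ell$. Then there are $\theta\in[\delta,\frac12]$ and an affine $\ell'$ such that
\[
|u-\ell'|\leq\theta^{1+\alpha}\quad\text{in }Q_\theta .
\]
\end{Prop}

\begin{proof}
Suppose that the statement fails for $u_k$, $\ell_k$ and $\delta_k\to0$. Let $q_k=D\ell_k$ and $f_k=u_k-\ell_k$. For $|x|<1$ and $|t|<1$ define
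\[
f_k^+(x,t)=\max_{|z|\leq1/2}\big(f_k(x,z,t)-4\delta_kz^2\big),\qquad f_k^-(x,t)=\min_{|z|\leq1/2}\big(f_k(x,z,t)+4\delta_kz^2\big).
\]
Since $f_k$ is $\delta_k$-Lipschitz in $z$, the extrema are attained where $|z|\leq\frac14$, and
\begin{equation}\label{close}
0\leq f_k^+-f_k^-\leq\delta_k,\qquad|f_k^\pm-f_k|\leq2\delta_k\quad\text{in }Q_1 .
\end{equation}
If $f_k^+-\phi$ has a local maximum, then $u_k-(\ell_k+\phi+4\delta_kz^2)$ has one at a corresponding point of $Q_1$. The first and second horizontal derivatives of $4\delta_kz^2$ are $O(\delta_k)$ in $Q_1$. Therefore, at the maximum,
\begin{equation}\label{approxeq}
\phi_t\leq\tr\big(A(\nu_k)D^2\phi\big)+C\delta_k,
\end{equation}
where $\nu_k$ is admissible for a vector $q_k+D\phi+O(\delta_k)$. The opposite inequality, with $-C\delta_k$, holds at local minima of $f_k^--\phi$. In particular
\[
\partial_tf_k^+\leq\mathcal M^+(D^2f_k^+)+C\delta_k,\qquad\partial_tf_k^-\geq\mathcal M^-(D^2f_k^-)-C\delta_k .
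\]

We first prove compactness. Let $K_r$ be a Euclidean cylinder compactly contained in $\{|x|<1,|t|<1\}$, and put
\[
s^+=\sup_{K_r}f_k^+,\qquad s^-=\inf_{K_r}f_k^-,\qquad\varpi(r)=s^+-s^- .
\]
By \eqref{close}, at each point either $f_k^--s^-\geq\varpi(r)/2$ or $s^+-f_k^+\geq\varpi(r)/2-\delta_k$. So Lemma \ref{growth} applies to one of these two functions and yields
\[
\varpi(r/2)\leq(1-c/2)\,\varpi(r)+C\delta_k .
\]
Iterating, we find that on each compact set the functions $f_k^\pm$ have a common H\"older modulus of continuity, up to an additive error $C\delta_k$. By the Arzel\`a--Ascoli argument and \eqref{close}, a subsequence of $f_k^\pm$ and $f_k$ converges locally uniformly to a continuous function $f(x,t)$. Passing to a further subsequence, we are in one of two cases.

\noindent{\bf Case 1.} $q_k\to q$. Letting $k\to\infty$ in \eqref{approxeq} and in its counterpart for $f_k^-$, we see that $f+\langle q,x\rangle$ solves the Euclidean equation.

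\noindent{\bf Case 2.} $|q_k|\to\infty$ and $q_k/|q_k|\to e$. Then $\nu_k\to e$ in \eqref{approxeq}. So $f$ solves the constant coefficient equation $f_t=\tr(A(e)D^2f)$ and is smooth.

In both cases $f$ satisfies \eqref{euclid} for some $\beta>\alpha$. Hence there are $\theta\in(0,\frac12)$ and an affine $\ell$ with $|f-\ell|\leq\frac12\theta^{1+\alpha}$ in $Q_\theta$. For large $k$ we get $\theta\geq\delta_k$ and $|u_k-\ell_k-\ell|\leq\theta^{1+\alpha}$ in $Q_\theta$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to prove \eqref{taylor} and \eqref{holder}. Fix $Z_0\in Q_{R/2}$ and apply \eqref{lip} in $Q_{R/2}(Z_0)\subset Q_R$. Map $Q_{R/4}(Z_0)$ onto $Q_1$ by a translation and a dilation. Subtract a constant from $u$ and divide by a suitable multiple of $\osc_{Q_R}u$. We may then assume that $|u|\leq1$ and $|Tu|\leq\delta$ in $Q_1$.

We construct radii $r_j$ and affine functions $\ell_j$, starting from $r_0=1$ and $\ell_0=0$, such that
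\[
|u-\ell_j|\leq r_j^{1+\alpha}\ \text{ in }Q_{r_j},\qquad\delta\leq r_{j+1}/r_j\leq\tfrac12 .
\]
Given $r_j$ and $\ell_j$, the function $r_j^{-1-\alpha}u(r_jx,r_j^2z,r_j^2t)$ solves \eqref{eq} in $Q_1$. It is within distance $1$ of an affine function, and its vertical derivative is at most $\delta r_j^{1-\alpha}\leq\delta$. So Proposition \ref{flat} provides $r_{j+1}$ and $\ell_{j+1}$.

Since $|\ell_{j+1}-\ell_j|\leq2r_j^{1+\alpha}$ for $|x|<r_{j+1}$, we have $|D\ell_{j+1}-D\ell_j|\leq2\delta^{-1}r_j^\alpha$. Summing, $\ell_j$ converges to an affine $\ell$ with
\[
|D\ell|\leq C,\qquad|u-\ell|\leq Cr^{1+\alpha}\ \text{ in }Q_r\quad\text{for all }r\leq1 .
\]
In particular $\hor u$ exists at the origin and equals $D\ell$. Scaling back, we obtain \eqref{taylor} for $Z\in Q_{R/4}(Z_0)$. It extends to all $Z\in Q_R$, because $R|\hor u(Z_0)|\leq C\osc_{Q_R}u$.

Now let $Z_0,Z_1\in Q_{R/2}$ and $r=d(Z_0,Z_1)$. If $r>R/2$, then \eqref{holder} follows from the last bound. Otherwise, subtract the expansions \eqref{taylor} at $Z_0$ and at $Z_1$ on $Q_r(Z_0)\subset Q_R$. We find an affine function with gradient $\hor u(Z_0)-\hor u(Z_1)$ that is bounded by $C(r/R)^{1+\alpha}\osc_{Q_R}u$ on $\{|x-x_0|<r\}$. This proves \eqref{holder}.
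\end{proof}

\section{Appendix: a proof of Corollary \ref{flow}}
We may assume that $t_1<\infty$. The function $\psi=(1+|x|^4+|z|^2)^{1/2}$ has bounded horizontal Hessian. So there is $C_0$ with $\tr(A(\nu)\hess\psi)\leq C_0$ for all $|\nu|\leq1$.

Let $u_\infty$ be the limit of $u_0$ at infinity, and let $\kappa>0$. If $P_0$ lies outside a large compact set, then
\[
u_0(P)\leq u_\infty+\kappa+\kappa\,\psi(P_0^{-1}*P)\quad\text{for all }P\in G.
\]
For each $\mu>0$, the function $u-\kappa\,\psi(P_0^{-1}*P)-\kappa C_0t-\mu/(t_1-t)$ attains its maximum on $G\times[0,t_1)$. By Definition \ref{def}, it can do so only at $t=0$. Letting $\mu\to0$ we get
\[
u(P_0,t)\leq u_\infty+\kappa(2+C_0t_1).
\]
The same argument applies to $-u$ and to $\pm v$. Hence $u$ and $v$ tend to the limits of their initial values at infinity, uniformly in $t$. If $u_0\leq v_0$, Theorem \ref{comparison} on large balls gives $u-\kappa\leq v$ for every $\kappa>0$. This proves (1).

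Let now $p=1$. Then $A(\nu)N=0$ whenever $\nu$ is admissible for $N$. By the chain rule, $\vartheta(u)$ is a solution for every smooth $\vartheta$ with $\vartheta'>0$.

Fix $\kappa>0$. For small $\delta>0$ the sets $\{u_0\geq-\delta\}$ are compact, and they decrease to $\{u_0\geq0\}\subset\{v_0>-\kappa\}$ as $\delta\to0$. So $\{u_0\geq-\delta\}\subset\{v_0>-\kappa\}$ for some $\delta>0$. Choose $\vartheta$ as above with
\[
\vartheta\leq-\kappa,\qquad\vartheta(0)=-2\kappa,\qquad\vartheta(-\delta)\leq\inf v_0 .
\]
Then $\vartheta(u_0)\leq v_0$, and (1) gives $\vartheta(u)\leq v$. Thus $v\geq-2\kappa$ wherever $u\geq0$. Letting $\kappa\to0$ proves (2). \qed

\end{document}
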